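\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\h}{h}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ub}{{\underline{b}}}
\newcommand{\ue}{{\underline{e}}}
\newcommand{\uj}{{\underline{j}}}
\newcommand{\uk}{{\underline{k}}}
\newcommand{\uu}{{\underline{u}}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

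\title{Unit equations with one unknown of large rank,\\ and the multiplicative rank of sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gamma\le(\C^\times)^n$ and $\Lambda\le\C^\times$ be groups of ranks $r$ and $s$. We prove that the equation $1+x_1+\cdots+x_n=y$ has at most $(r+s+2)^{C(n)(r+1)}$ non-degenerate solutions in $\Gamma\times\Lambda$. This is polynomial in $s$, whereas the bounds of Beukers--Schlickewei and Evertse--Schlickewei--Schmidt are exponential. Consequently, any $N$ non-degenerate, non-proportional sums of a fixed number of elements of a group of finite rank include $\gg N^c$ multiplicatively independent ones. For sums of two terms ordered by height we find the rank asymptotically. For instance, the numbers $2^a+3^b$ with $1\le a,b\le N$ generate a group of rank $(1+o(1))N^2$.
\end{abstract}

{\footnotesize\tableofcontents}

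\section{Introduction}

How many multiplicative relations can hold between sums of elements of finitely generated multiplicative groups? Bilu and Luca~\cite{BL26} study this question for a fixed number $m$ of sums $x_i+y_i$, with $x_i$ and $y_i$ taken from two groups having finite intersection. They settle the case $m=2$, settle $m=3$ under the $abc$-conjecture, and propose a conjecture for every $m$. Here we put no bound on the number of sums, and we allow more than two terms. Given $N$ sums, we ask for the rank of the group that they generate.

This is a question about the unit equation. Let $\Gamma\le(\C^\times)^n$ and $\Lambda\le\C^\times$ be groups of finite ranks $r$ and $s$, not necessarily finitely generated. Consider
\begin{equation}
\label{emain}
1+x_1+\cdots+x_n=y,\qquad (x_1,\ldots,x_n)\in\Gamma,\quad y\in\Lambda .
\end{equation}
A solution is \textit{non-degenerate} if no non-empty subsum of the left-hand side vanishes. The classical result is due to Beukers and Schlickewei~\cite{BS96} for $n=1$, and to Evertse, Schlickewei and Schmidt~\cite{ESS02} in general. The constant was improved by Amoroso and Viada~\cite{AV09}.

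\begin{theorem}
\label{thess}
Equation~\eqref{emain} has at most $e^{C(n)(r+s+1)}$ non-degenerate solutions.
\end{theorem}

Thus $N$ sums generate a group of rank at least of order $\log N$. When all the unknowns come from groups of large rank, no polynomial bound is possible. Erd\H os, Stewart and Tijdeman~\cite{EST88} showed this for $n=1$. For large fixed $n$ the number of solutions can even be exponential in the rank, by Bloom, Sawin, Schildkraut and Zhelezov~\cite{BSSZ26}.

\subsection{Results}

Our main result says that the rank of one unknown enters only polynomially.

\begin{theorem}
\label{thmain}
For every $n\ge1$ there is an effectively computable $C(n)$ such that equation~\eqref{emain} has at most
$$
(r+s+2)^{C(n)(r+1)}
$$
non-degenerate solutions.
\end{theorem}

The bound does not depend on the field of definition of the groups or on the heights of their generators. A polynomial in $s$ is the right shape, and its degree must grow with the other parameters.

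\begin{example}
Expanding $(1+2^{a_1})\cdots(1+2^{a_k})$ for $1\le a_1,\ldots,a_k\le s$, we get $s^k$ non-degenerate solutions of~\eqref{emain} with $n=2^k-1$, a group $\Gamma$ of rank $k$, and a group $\Lambda$ of rank at most $s$.
\end{example}

For sumsets, the logarithmic lower bound becomes a power.

\begin{corollary}
\label{cosums}
Let $k\ge2$, and let $\Gamma_1,\ldots,\Gamma_k\le\C^\times$ be groups whose ranks add up to $r$. Take $N$ pairwise non-proportional tuples $(x_1,\ldots,x_k)\in\Gamma_1\times\cdots\times\Gamma_k$ with no vanishing subsum. Then among the $N$ sums $x_1+\cdots+x_k$ there are at least $N^{c/(r+1)}-2r-2$ multiplicatively independent ones, where $c>0$ depends only on $k$.
\end{corollary}

\begin{corollary}
\label{corec}
Let $u_k=\gamma_0\alpha_0^k+\cdots+\gamma_n\alpha_n^k$, where $n\ge1$, all $\gamma_j,\alpha_j$ lie in $\C^\times$, and no quotient $\alpha_i/\alpha_j$ with $i\ne j$ is a root of unity. If $\Lambda\le\C^\times$ has rank $s$, then $u_k\in\Lambda$ for at most $(s+2)^{C'(n)}$ integers $k$.
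\end{corollary}

For comparison, Shparlinski~\cite{Sh90} showed that at most $O(s(\log N)^2)$ of the first $N$ terms of a fixed non-degenerate integer recurrence are composed of $s$ given primes. See~\cite{BHOS25} for this result and its use in counting dependent tuples of terms. Corollary~\ref{corec} has a larger exponent of $s$, but it is uniform in the sequence and in $N$, and it allows any group of rank $s$. Such a group may involve arbitrarily many primes.

For two summands of bounded height we can determine the rank asymptotically. Up to a factor from the group, such a sum has the form $x-1$. Let $\Lambda\le\bar\Q^\times$ be finitely generated, with torsion subgroup $\mu$, and let $\Lambda(H)$ be the set of its elements of height at most $H$. There are the obvious identities
\begin{equation}
\label{eobvious}
x^{-1}-1=-x^{-1}(x-1),\qquad x^p-1=\pm\prod_{\zeta^p=1}(\zeta x-1),
\end{equation}
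the second of which stays within $\Lambda$ when the prime $p$ divides $|\mu|$. Accordingly, call $x\in\Lambda\smallsetminus\mu$ \textit{reduced} if it is not a $p$th power in $\Lambda$ for any prime $p$ dividing $|\mu|$. Let $\cR(H)$ contain one element from each pair $\{x,x^{-1}\}$ of reduced elements of $\Lambda(H)$. Our second result says that~\eqref{eobvious} accounts for almost all relations, however long they are.

\begin{theorem}
\label{thasym}
Let $\Lambda$ have rank $r\ge2$, and let $H\to\infty$. One can remove $o(H^r)$ elements from $\cR(H)$ so that the numbers $x-1$, for the remaining $x$, are multiplicatively independent modulo $\Lambda$. The group generated by all $x-1$ with $x\in\Lambda(H)\smallsetminus\{1\}$ has rank
$$
\Bigl(\frac12\prod_{p\,\mid\,|\mu|}\bigl(1-p^{-r-1}\bigr)+o(1)\Bigr)\,|\Lambda(H)| .
$$
\end{theorem}

In rank $1$ the role of this theorem is played by Schinzel's theorem on primitive divisors~\cite{Sc74}.

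\begin{example}
In $\Lambda=\langle-1,2,3\rangle$ the elements $-2^a3^{-b}$ with $1\le a,b\le N$ are reduced, and no two are inverse to each other. Hence the $N^2$ numbers $2^a+3^b$ generate a group of rank $(1+o(1))N^2$. In particular, their product has at least $(1+o(1))N^2$ distinct prime factors.
\end{example}

For fixed $m$, the question of Bilu and Luca is one of unlikely intersections, and proofs of the Zilber--Pink conjecture have recently been announced; see the account in~\cite{DO26}. Those results concern a fixed ambient dimension, whereas our concern is the dependence on the number of sums. We do not use them.

\subsection{A conjecture}

We do not expect the exponent in Theorem~\ref{thmain} to be optimal. Theorem~\ref{thasym} suggests the following statement, which we cannot prove.

\begin{conjecture}
For $n=1$ and every $\eps>0$, equation~\eqref{emain} has $O_{r,\eps}\bigl((s+2)^{1+\eps}\bigr)$ solutions.
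\end{conjecture}

\subsection*{Plan of the paper}

The proof of Theorem~\ref{thess} covers a sphere in a space of dimension $r+s$ by small balls, which produces the exponential. We do this only in the $r$-dimensional space attached to $\Gamma$. The group $\Lambda$ is used differently. The functions $v\mapsto\log|y|_v$, $y\in\Lambda$, have after normalization a common majorant of integral $s$. Therefore many solutions force several values of $y$ to be small at the same places, and we show that this cannot happen when the points of $\Gamma$ have almost the same direction.

Section~\ref{stools} collects the tools. Section~\ref{schains} treats solutions of very different heights, using Vojta's method in the form given to it by Faltings~\cite{Fa91}. Section~\ref{sclusters} treats solutions that are close to each other. It replaces Mumford's gap principle by an interpolation determinant and, for small heights, by equidistribution. Theorem~\ref{thmain} and its corollaries are deduced in Section~\ref{sproof}. Theorem~\ref{thasym} is proved in Section~\ref{sasym}, independently of Sections~\ref{schains}--\ref{sproof}.

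\section{Notation and conventions}

Except in Section~\ref{sasym}, constants, including those in $O(\cdot)$, are effective and depend only on $n$, unless the contrary is said. The letters $R$ and $D$ denote integers $\ge2$, so that $R^{O(1)}$ absorbs constant factors. We write $|\cdot|$ for the sup-norm on $\R^n$ and $|\cdot|_1$ for the sum of the absolute values of the coordinates.

Let $K$ be a number field containing all the numbers under consideration. Let $M_K$ be its set of places, with absolute values extending the usual ones on $\Q$. All functions on $M_K$ have finite support, and we often omit the argument $v$. We put
$$
\int\phi:=\sum_{v\in M_K}\frac{[K_v:\Q_v]}{[K:\Q]}\,\phi(v),\qquad \|\phi\|:=\int|\phi| .
$$
These quantities do not change when $K$ is enlarged. The indicator function of the infinite places is denoted by $\iota$. Thus $\int\iota\phi$ is the mean of $\phi$ over the embeddings $K\to\C$.

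For $P=(x_1,\ldots,x_n)\in(K^\times)^n$, let $\ell(P)$ be the function $v\mapsto(\log|x_j|_v)_j\in\R^n$. The product formula reads $\int\ell(P)=0$. The height $\h(P):=\int\log\max\{1,|x_1|_v,\ldots,|x_n|_v\}$ satisfies
\begin{equation}
\label{ehl}
\|\ell(x)\|=2\h(x)\quad(x\in K^\times),\qquad \h(P)\le\|\ell(P)\|\le2n\h(P).
\end{equation}

Let $f=\sum f_\uk X^\uk$ be a non-zero Laurent polynomial. It has \textit{size at most $R$} if $|\uk|\le R$ for all its exponents. We put $|f|_v:=\max|f_\uk|_v$ and $\h(f):=\int\log|f|_v$, and we use the same projective height for coefficient vectors. The \textit{terms of $f$ at $P$} are the non-zero numbers $f_\uk P^\uk$, and $|f|_{P,v}$ is the largest of their $v$-adic absolute values. We call $f$ \textit{non-degenerate at $P$} if no non-empty subsum of these terms vanishes. When $f(P)\ne0$, we define the \textit{proximity function}
$$
\lambda_f(P):\ v\mapsto\log^+\frac{|f|_{P,v}}{|f(P)|_v}.
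$$
It is unchanged when $f$ is multiplied by a monomial or a constant.

A \textit{change of variables of size $B$} is a monomial automorphism of $\Gm^n$ whose matrix and inverse matrix have entries of absolute value at most $B$. Every primitive vector of norm at most $R$ is the last row of such a matrix with $B=R^{O(1)}$.

\section{Majorants, the product theorem, small points}
\label{stools}

\subsection{Two lemmas of linear algebra}

The first lemma is a familiar use of Auerbach bases; compare the well-conditioned bases of~\cite{DDHKM09}.

\begin{lemma}
\label{lemaj}
Let $V$ be a real vector space of functions on $M_K$, of dimension $s$. There is a function $G\ge0$ with $\int G=s$ such that $|\phi|\le\|\phi\|\,G$ for all $\phi\in V$.
\end{lemma}

\begin{proof}
Choose $e_1,\ldots,e_s\in V$ of norm $1$ whose determinant has the largest possible absolute value. By Cramer's rule, the coordinates of $\phi$ in this basis are at most $\|\phi\|$ in absolute value. Take $G=|e_1|+\cdots+|e_s|$.
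\end{proof}

\begin{lemma}
\label{lesiegel}
Let $U\le K^N$ be spanned by vectors of height at most $\eta$. Let $W\ne0$ be the intersection of $U$ with a coordinate subspace. Then $W$ contains a non-zero vector of height at most $N(\eta+\log N)/\dim W+O_K(1)$.
\end{lemma}

\begin{proof}
By Hadamard's inequality, the Arakelov height of $U$ is at most $N(\eta+\log N)$. A coordinate subspace has height $0$, so the same bound holds for $W$ by \cite[Theorem~2.8.13]{BG06}. Now apply the Bombieri--Vaaler theorem \cite[Theorem~2.9.4]{BG06}.
\end{proof}

\subsection{Two theorems of Diophantine geometry}

Put $m:=n+1$, and let $X_1,\ldots,X_m$ be blocks of $n$ variables each. We need the following consequence of Faltings' product theorem~\cite{Fa91}.

\begin{theorem}
\label{thprod}
There is a constant $c$ with the following property. Let $0<\tau\le1/2$, and let $d_1,\ldots,d_m$ be positive integers with $d_i/d_{i+1}\ge\tau^{-c}$. Let $Q\in\bar\Q[X_1,\ldots,X_m]$ be non-zero, of degree at most $d_i$ in $X_i$. Assume that $\partial^{\uj}Q(P_1,\ldots,P_m)=0$ whenever $\sum_i|\uj_i|_1/d_i\le\tau$. Then, for some $i$, the point $P_i$ is a zero of a non-zero polynomial $F$ over $\bar\Q$ with
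$$
\deg F\le\tau^{-c},\qquad d_i\h(F)\le\tau^{-c}\bigl(\h(Q)+d_1+\cdots+d_m\bigr).
$$
\end{theorem}

The corollary to Evertse's explicit product theorem~\cite{Ev95} gives a proper subvariety containing $P_i$ whose degree and height obey these bounds; see also~\cite{Re01}. One obtains $F$ by specializing its Chow form.

The next statement is a weak form of R\'emond's quantitative Mordell--Lang theorem for tori~\cite{Re02}, applied to each component of a hypersurface. We shall apply it to $\Gamma$ only, never to $\Lambda$.

\begin{theorem}
\label{thremond}
Let $F$ be a non-zero Laurent polynomial over $\bar\Q$ in $k\le n$ variables, of size at most $E$, where $E\ge2$. The zeros of $F$ in a subgroup of $(\bar\Q^\times)^k$ of rank at most $r$ are covered by $E^{O(r+1)}$ translates of subtori (possibly points), on each of which $F$ vanishes identically.
\end{theorem}

\subsection{Small points and sparse polynomials}

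We write $\E$ for the mean over the embeddings $\sigma:K\to\C$.

\begin{lemma}
\label{leweyl}
There is an absolute constant $c$ with the following property. Let $N\ge2$ and $\alpha\in K^\times$. If $\h(\alpha)\le N^{-c}$ and $\alpha^q\ne1$ for $1\le q\le N^c$, then $\bigl|\E(\sigma\alpha/|\sigma\alpha|)\bigr|\le1/N$.
\end{lemma}

\begin{proof}
Let $d$ be the degree of $\alpha$. If $\alpha$ is not a root of unity, then $\h(\alpha)\gg d^{-2}$ by Dobrowolski~\cite{Do79}. If it is one, its order is $O(d^2)$. In both cases $d\gg N^{c/2}$. By the theorem of Langevin and Mignotte~\cite{Mi89}, the arguments of the conjugates of $\alpha$ have discrepancy $O\bigl((\h(\alpha)+d^{-1}\log2d)^{1/3}\bigr)$; see also \cite[Theorem~10]{CD24}. The mean in question is at most a constant times this discrepancy.
\end{proof}

\begin{lemma}
\label{leminor}
Let $g$ be a Laurent polynomial over $K$ with $n+1$ terms. Assume that multiplication by $g$ maps the span of $N'$ given monomials into the span of $N$ given monomials, and let $\Omega$ be its $N\times N'$ matrix. Then for every $v$ some $N'\times N'$ minor $\Omega_J$ satisfies
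$$
|\Omega_J|_v\ge2^{-(n+1)N\iota(v)}\,|g|_v^{N'} .
$$
\end{lemma}

\begin{proof}
We may assume that $|g|_v=1$. If $v$ is finite, then multiplication by the reduction of $g$ is injective, so some minor is a unit.

If $v$ is infinite, we use Szeg\H o's argument. Write $\oint$ for the mean over the unit torus. Then $\Omega^*\Omega$ is the matrix of the Hermitian form $p\mapsto\oint|gp|^2$. For an orthonormal basis of eigenvectors $p_\nu$ we have $\sum|p_\nu|^2=N'$ on the torus. Jensen's inequality gives
$$
\log\det\Omega^*\Omega=\sum_\nu\log\oint|g|^2|p_\nu|^2\ge2N'\oint\log|g| .
$$
The Mahler measure of a polynomial with $n+1$ terms is at least $2^{-n}$ times its largest coefficient~\cite{AkV19}. Hence $\det\Omega^*\Omega\ge2^{-2nN'}$. By the Cauchy--Binet formula, this determinant is the sum of at most $2^N$ numbers $|\Omega_J|^2$.
\end{proof}

\section{Chains}
\label{schains}

Let $L\ge2$. An \textit{$L$-chain} in $\Gm^n$ is a finite sequence of pairs $(P_i,H_i)$, with $P_i\in(K^\times)^n$ and $H_i\in\R$, such that for some $w:M_K\to\R^n$
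\begin{equation}
\label{echain}
H_1\ge L,\qquad H_{i+1}\ge LH_i,\qquad \|w\|\le1,\qquad \|H_i^{-1}\ell(P_i)-w\|\le L^{-1}.
\end{equation}
A subsequence of an $L$-chain is an $L'$-chain for every $2\le L'\le L$. If we apply a change of variables of size $B$, forget the last coordinate and replace $H_i$ by $nBH_i$, we get an $L$-chain in $\Gm^{n-1}$.

\subsection{An inequality of Vojta type}

\begin{proposition}
\label{prvojta}
Let $n\ge1$ and $m=n+1$. There is a constant $a$ with the following property. Let $L\ge R^a$, let $(P_i,H_i)_{1\le i\le m}$ be an $L$-chain in $\Gm^n$, and let $f_i$ be Laurent polynomials of size at most $R$ with $f_i(P_i)\ne0$ and $\h(f_i)\le H_i/L$. Assume that
\begin{equation}
\label{eoverlap}
\int\min_i\frac{\lambda_{f_i}(P_i)}{H_i}\ge\frac1R .
\end{equation}
Then, for some $i$, the point $P_i$ is a zero of a non-zero polynomial $F$ with $\deg F\le R^a$ and $\h(F)\le R^aH_i/L$.
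\end{proposition}

Multiplying by monomials, we assume that the $f_i$ are polynomials with partial degrees at most $2R$. Put $D:=(2R+1)^n$, $\lambda_i:=\lambda_{f_i}(P_i)$ and $P:=(P_1,\ldots,P_m)$. We begin with a local estimate.

\begin{lemma}
\label{leschwarz}
Let $M\ge1$, and let $0\le e_i\le M$ be integers. Let $T$ be a non-zero polynomial of total degree at most $M$ in the ideal generated by $f_1(X_1)^{e_1},\ldots,f_m(X_m)^{e_m}$. Then, at every place,
$$
\log|T(P)|_v\le\log|T|_{P,v}-D^{-1}\min_ie_i\lambda_i+O(DM)\,\iota .
$$
\end{lemma}

\begin{proof}
If $\lambda_i\le D\iota\log4$ for some $i$, this follows from the triangle inequality. Assume the contrary.

Write $P_i=(x_{ij})_j$ and substitute $X_{ij}=x_{ij}Z_i^{(2R+1)^{j-1}}$. Then $f_i$ becomes a polynomial $g_i(Z_i)$ of degree less than $D$, whose coefficients are the terms of $f_i$ at $P_i$. Comparing $|g_i(1)|_v$ with $|g_i|_v$, we get
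$$
\prod_\zeta\frac{|1-\zeta|_v}{\max\{1,|\zeta|_v\}}\le2^{\iota\deg g_i}e^{-\lambda_i},
$$
where $\zeta$ runs over the roots of $g_i$. So for some root $\zeta_i$ the corresponding factor is at most $2^\iota e^{-\lambda_i/D}<2^{-\iota}$. It follows that $|\zeta_i|_v\le2^\iota$ and $|1-\zeta_i|_v\le4^\iota e^{-\lambda_i/D}<1$.

The polynomial $T$ becomes a polynomial of degree at most $DM$, which we expand in powers of the $Z_i-\zeta_i$. Every monomial that occurs is divisible by $(Z_i-\zeta_i)^{e_i}$ for some $i$. The coefficients are at most $e^{O(DM)\iota}|T|_{P,v}$ in absolute value. Now put $Z_1=\cdots=Z_m=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prvojta}]
Put $\theta:=\tau/(8nDR)$, where $\tau=R^{-O(1)}$ is chosen so small that
\begin{equation}
\label{etau}
(4n^2R\tau)^{m}\le\tfrac12(\theta/2m)^n .
\end{equation}
This is possible because $m>n$. Let $Y$ be a real number, large in terms of all the data, including $K$. Put
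$$
d_i:=\lfloor Y/H_i\rfloor,\qquad E_i:=\lceil\tau d_i\rceil,\qquad M:=d_1+\cdots+d_m\le mY/L .
$$

\textit{The auxiliary polynomial.} Let $\mathcal P_i$ be the space of polynomials in $X_i$ of degree at most $d_i$. Put $\mathcal P:=\mathcal P_1\otimes\cdots\otimes\mathcal P_m$ and $N:=\dim\mathcal P$. Let $U_i\le\mathcal P_i$ consist of the products of $f_i^{E_i}$ by polynomials of degree at most $d_i-2nRE_i$. Its codimension is at most
$$
2nRE_i\binom{d_i+n-1}{n-1}\le4n^2R\tau\dim\mathcal P_i .
$$
Let $U$ be the kernel of the map $\mathcal P\to\bigotimes_i(\mathcal P_i/U_i)$. It has codimension at most $(4n^2R\tau)^mN$. It is spanned by products of the $f_i^{E_i}$ by monomials, and these have height at most $E_i\bigl(\h(f_i)+\log D\bigr)\le R^{O(1)}Y/L$.

For a monomial $X_1^{\uk_1}\cdots X_m^{\uk_m}\in\mathcal P$, the vector $\sum_iH_i\uk_i$ lies in $[0,mY]^n$. By the box principle, there is $\uu\in[0,mY]^n$ such that at least $(\theta/2m)^nN$ of these monomials satisfy
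\begin{equation}
\label{eslab}
\Bigl|\sum_iH_i\uk_i-\uu\Bigr|\le\theta Y .
\end{equation}
By~\eqref{etau}, their span meets $U$ in dimension at least $\frac12(\theta/2m)^nN=R^{-O(1)}N$. Since $\log N=O(\log Y)$, Lemma~\ref{lesiegel} provides a non-zero $Q\in U$, all of whose monomials satisfy~\eqref{eslab}, with
\begin{equation}
\label{ehq}
\h(Q)\le R^{O(1)}Y/L .
\end{equation}

\textit{Vanishing.} Let $\sum_i|\uj_i|_1/d_i\le\tau/2$, and put $T:=X^{\uj}\partial^{\uj}Q/\uj!$. Assume that $T(P)\ne0$. The monomials of $T$ are among those of $Q$, and $|T|_v\le2^{M\iota}|Q|_v$. Moreover, $T$ lies in the ideal generated by the $f_i^{e_i}$, where
$$
e_i:=E_i-|\uj_i|_1\ge\tau d_i/2\ge\tau Y/(4H_i).
$$
By~\eqref{eslab} and the inequality $H_i|\uk_i|_1\le Y$, every monomial of $T$ satisfies
$$
\sum_i\langle\uk_i,\ell(P_i)\rangle\le\langle\uu,w\rangle+n\theta Y|w|+Y\sum_i|H_i^{-1}\ell(P_i)-w| .
$$
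The product formula and~\eqref{echain} give $|\int w|\le1/L$. Hence the right-hand side has integral at most $n\theta Y+O(Y/L)$. Now integrate the inequality of Lemma~\ref{leschwarz}. Using the product formula,~\eqref{eoverlap} and~\eqref{ehq}, we obtain
$$
0\le n\theta Y-\frac{\tau Y}{4DR}+\frac{R^{O(1)}Y}L=-\frac{\tau Y}{8DR}+\frac{R^{O(1)}Y}L .
$$
This is false when $a$ is large. Thus $\partial^{\uj}Q(P)=0$ for all these $\uj$.

\textit{Conclusion.} We have $d_i/d_{i+1}\ge L/2$. So, for large $a$, Theorem~\ref{thprod} applies with $\tau/2$ in place of $\tau$. It gives $i$ and $F$ with $F(P_i)=0$, $\deg F\le R^{O(1)}$ and $d_i\h(F)\le R^{O(1)}Y/L$. Since $d_i\ge Y/(2H_i)$, the proposition follows.
\end{proof}

\subsection{The length of a chain}

The next proposition is a quantitative relative of Evertse's lower bound for sums of $S$-units~\cite{Ev84}. The fixed set $S$ is replaced by a majorant $G$, and the bound is polynomial in $\int G$.

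\begin{proposition}
\label{prchain}
For every $n\ge0$ there is a constant $c_n$ with the following property. Let $L\ge R^{c_n}$, and let $(P_i,H_i)_{1\le i\le N}$ be an $L$-chain in $\Gm^n$. Let $f_i$ be a Laurent polynomial of size at most $R$, non-degenerate at $P_i$, with $\h(f_i)\le H_i/L$. Assume that some function $G\ge0$ satisfies
\begin{equation}
\label{ehyp}
\int G\le R,\qquad \int\min\Bigl\{G,\frac{\lambda_{f_i}(P_i)}{H_i}\Bigr\}\ge\frac1R\quad(1\le i\le N).
\end{equation}
Then $N\le R^{c_n}$.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=0$ the $f_i$ are constants and their proximity functions vanish, so $N=0$. Let $n\ge1$. The constant $c_n$ will be chosen last.

\medskip
\textit{Step 1. Almost all the points satisfy a small equation.} Put $m:=n+1$ and $N_0:=2mR^2$. Take any $N_0$ indices. Let $g_i$ be the second integrand in~\eqref{ehyp}, and let $g^*(v)$ be the $m$th largest of the $N_0$ numbers $g_i(v)$. Then $\sum g_i\le mG+N_0g^*$, whence $\int g^*\ge1/N_0$. Since $g^*\le\sum_{|I|=m}\min_{i\in I}g_i$, some set $I$ of $m$ indices satisfies $\int\min_{i\in I}g_i\ge N_0^{-m-1}$.

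Apply Proposition~\ref{prvojta} to this set, with $N_0^{m+1}$ in place of $R$. We conclude that, after discarding fewer than $N_0$ indices, every $P_i$ is a zero of a non-zero polynomial $F_i$ with
$$
\deg F_i\le R_1,\qquad \h(F_i)\le R_1H_i/L,\qquad R_1=R^{O(1)} .
$$
Replace $F_i$ by a minimal vanishing subsum. Then $F_i$ has at least two terms, and each of its proper non-empty subsums is non-degenerate at $P_i$.

Let $L_1:=R^{a_1}\le L$, where the constant $a_1$ will be fixed in Step~2. Say that $i$ is of the \textit{first kind} if $\h(P_i^\ub)\le H_i/L_1$ for some $\ub\in\Z^n$ with $0<|\ub|\le R_1$, and of the \textit{second kind} otherwise.

\medskip
\textit{Step 2. The first kind.} In this step the implied constants do not depend on $a_1$. We may take $\ub$ primitive. There are $R^{O(1)}$ choices for $\ub$, so we consider only the indices with a given $\ub$. After a change of variables of size $R^{O(1)}$, we have $P_i=(P_i',z_i)$ with $\h(z_i)\le H_i/L_1$.

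Put $f_i':=f_i(\,\cdot\,,z_i)$. The terms of $f_i'$ at $P_i'$ are subsums of the terms of $f_i$ at $P_i$, so $f_i'$ is non-degenerate at $P_i'$. Normalize $f_i$ to have a coefficient equal to $1$. Then every coefficient of $f_i'$ has height at most
$$
R^{O(1)}\bigl(\h(f_i)+\h(z_i)+1\bigr)\le R^{O(1)}H_i/L_1 .
$$
The same bound holds for the quotient of any term of $f_i$ by the term of $f_i'$ that contains it. Let $\beta_i$ be the sum of the functions $\log^+|\cdot|_v$ of these quotients. Then
$$
\h(f_i')\le R^{O(1)}H_i/L_1,\qquad \lambda_{f_i}(P_i)\le\lambda_{f_i'}(P_i')+\beta_i,\qquad \int\beta_i\le R^{O(1)}H_i/L_1 .
$$
For large $a_1$ we get $\int\min\{G,\lambda_{f_i'}(P_i')/H_i\}\ge1/(2R)$. After multiplying the $H_i$ by a common factor $R^{O(1)}$, the points $P_i'$ form a chain in $\Gm^{n-1}$. They satisfy~\eqref{ehyp} with some $R'=R^{O(1)}$ in place of $R$, and the $f_i'$ have size at most $R'$. Fix $a_1$ so large that also $\h(f_i')\le H_i/(R')^{c_{n-1}}$. By induction, there are $R^{O(1)}$ indices of the first kind.

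\medskip
\textit{Step 3. The second kind.} Now $L_1=R^{O(1)}$. Fix an index of the second kind and omit it from the notation. Let $\cS$ be the set of exponents of $F$, and write $\ell:=\ell(P)$. For $I\subset\cS$, let $F_I$ be the corresponding subsum. Put
$$
\rho:=\max_{\uk\in\cS}\langle\uk,\ell\rangle-\min_{\uk\in\cS}\langle\uk,\ell\rangle .
$$
Since the index is of the second kind, $\int\rho\ge H/L_1$. Also $\rho\le R^{O(1)}|\ell|$.

Choose a small $\eta=R^{-O(1)}<1$; in particular, we require $\eta\rho\le|\ell|$. Let $v$ be a place with $\rho(v)>0$. The exponents $\uk$ for which $\langle\uk,\ell(v)\rangle$ is within $\eta\rho$ of the maximum lie in an affine hyperplane. Indeed, otherwise they would have $n$ independent differences, and Cramer's rule would give $|\ell|\le R^{O(1)}\eta\rho\le R^{O(1)}\eta|\ell|$, which is false for small $\eta$.

The interval of length $\eta\rho$ just below the maximum contains an open interval of length $\eta\rho/|\cS|$ that is free of the values $\langle\uk,\ell(v)\rangle$. Let $I$ be the set of exponents whose values lie above this gap. Then $I$ is a proper non-empty subset of $\cS$, it lies in an affine hyperplane, and it is cut out of $\cS$ by a half-space. Call subsets with these properties \textit{admissible}. There are at most $(|\cS|+1)^{n+1}=R^{O(1)}$ of them.

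Since $F_I(P)=-F_{\cS\smallsetminus I}(P)$, at the place $v$ we have
$$
\lambda_{F_I}(P)\ge\frac{\eta\rho}{|\cS|}-\beta,\qquad\text{where}\quad \beta:=\iota\log|\cS|+\max_{\uk,\uk'\in\cS}\log|F_\uk/F_{\uk'}|_v .
$$
Here $\beta\ge0$ and $\int\beta\le R^{O(1)}H/L$. Therefore, at every place,
$$
\sum_{I\ \text{admissible}}\min\{|\ell|,\lambda_{F_I}(P)\}\ge\frac{\eta\rho}{|\cS|}-\beta .
$$
Integrate, divide by $H$ and use~\eqref{echain}. When $c_n$ is large, we find an admissible $I$ with
$$
\int\min\Bigl\{|w|,\frac{\lambda_{F_I}(P)}H\Bigr\}\ge R^{-O(1)} .
$$

The hyperplane containing $I$ can be chosen with a primitive normal vector of norm $R^{O(1)}$. So we may consider only the indices with a given normal vector. After a common change of variables of size $R^{O(1)}$ and division by a monomial, each $F_I$ involves only $n-1$ variables. It is non-degenerate at $P$, and its height is at most $R_1H/L$. When $c_n$ is large, the induction hypothesis applies, with $|w|$ in the role of $G$ and $R^{O(1)}$ in the role of $R$. Hence there are $R^{O(1)}$ indices of the second kind.

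None of the implied constants depends on $c_n$, so the proposition is proved.
\end{proof}

\section{Clusters}
\label{sclusters}

In this section $\Gamma\le(K^\times)^n$ and $\Lambda\le K^\times$ are finitely generated, of ranks at most $r$ and $s$. We put
$$
R:=r+s+2,\qquad f:=1+X_1+\cdots+X_n,\qquad H(P):=\|\ell(P)\| .
$$
A \textit{solution} is a point $P\in\Gamma$ at which $f$ is non-degenerate and such that $f(P)\in\Lambda$.

The functions $\ell(y)$ for $y\in\Lambda$ and the coordinates of the functions $\ell(P)$ for $P\in\Gamma$ span a space of dimension at most $nr+s$. Moreover, $\h(f(P))\le H(P)+\log(n+1)$. By Lemma~\ref{lemaj}, there is a function $G$ such that every solution satisfies
\begin{equation}
\label{eG}
|\ell(P)|+|\ell(f(P))|\le\bigl(1+H(P)\bigr)G,\qquad \int G=O(R).
\end{equation}

Put $x_0:=1$. Call a set of solutions \textit{separated} if each of the functions $x_j/x_{j'}$, for $0\le j'<j\le n$, is injective on it.

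\begin{proposition}
\label{prcluster}
There is a constant $c$ with the following property. If $\cA$ is a finite separated set of solutions and
\begin{equation}
\label{ecluster}
\|\ell(P/P')\|\le R^{-c}\bigl(1+H(P')\bigr)\qquad(P,P'\in\cA),
\end{equation}
then $|\cA|\le R^{O(r+1)}$.
\end{proposition}

The proof occupies the rest of this section. It involves a large integer constant $\kappa$, which is chosen after the constants $a_2$ and $a_3$ below, and before $c$.

\subsection{Passing to a generic subset}

We claim that there are a subset $\cA'\subset\cA$, an integer $0\le k\le n$ and a change of variables of size $D$, with new coordinates $T_1,\ldots,T_n$, such that:
\begin{enumerate}
\item $R\le D\le R^{O_\kappa(1)}$ and $|\cA'|\ge|\cA|^{2^{-n-1}}R^{-O_\kappa(1)}$;
\item the coordinates $T_{k+1},\ldots,T_n$ are constant on $\cA'$;
\item every non-constant monomial in $T_1,\ldots,T_k$ of size at most $D^\kappa$ is injective on $\cA'$.
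\end{enumerate}

Start with $\cA'=\cA$, $k=n$ and $D=R$. Suppose that some monomial as in~(3) takes the same value at more than $|\cA'|^{1/2}$ points. It is a power of a primitive monomial, which is then constant on at least $|\cA'|^{1/2}D^{-\kappa}$ points. Pass to these points, make the primitive monomial the coordinate $T_k$, decrease $k$ by $1$, and replace $D$ by $D^{O(\kappa)}$. This can happen at most $n$ times. When no such monomial exists, a greedy choice gives at least $|\cA'|^{1/2}(2D^\kappa+1)^{-n}$ points satisfying~(3). This proves the claim.

It now suffices to show that $|\cA'|\le D^{O(r+1)}$. We may assume that $|\cA'|\ge2$, so that $k\ge1$. Fix $P_0=(\alpha_1,\ldots,\alpha_n)\in\cA'$, and put $\alpha_0:=1$ and $H:=H(P_0)$. For $P\in\cA'$, let $t=t(P)$ consist of the first $k$ new coordinates of $P/P_0$. These points lie in a group of rank at most $r$. We have $x_j=\alpha_jt^{\ue_j}$ for fixed $\ue_j\in\Z^k$ with $|\ue_j|\le D$ and $\ue_0=0$. The vectors $\ue_0,\ldots,\ue_n$ are distinct because $\cA$ is separated. Thus
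$$
f(P)=g(t),\qquad\text{where}\quad g:=\sum_{j=0}^n\alpha_jT^{\ue_j}.
$$
If $c$ is large in terms of $\kappa$, then~\eqref{ecluster} gives
\begin{equation}
\label{etsmall}
\|\ell(t)\|\le D^{-\kappa}(1+H),\qquad 1+H(P)\le2(1+H).
\end{equation}
In the next two subsections the implied constants do not depend on $\kappa$.

\subsection{Bounding the height}

We show that either $|\cA'|\le D^{O(r+1)}$ or
\begin{equation}
\label{eHsmall}
H=O(\log D).
\end{equation}
Let $E:=D^{a_2}$, where $a_2$ is a large integer constant. Let $\cB$ and $\cB'$ be the sets of $\ub\in\Z^k$ with $|\ub|\le E$ and $|\ub|\le E-D$, respectively. Their cardinalities $N$ and $N'$ satisfy $N-N'\le nDN/E$.

Suppose that a non-zero Laurent polynomial $F$ of size at most $E$ vanishes at all the points $t(P)$. If $F$ vanishes on a translate of a subtorus, then two of its monomials are proportional on that translate. Since $2E\le D^\kappa$, property~(3) shows that the translate contains at most one of our points. Theorem~\ref{thremond} then gives $|\cA'|\le D^{O(r+1)}$.

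Otherwise, among the $t(P)$ there are points $t_1,\ldots,t_N$ with
$$
\Theta:=\det\bigl(t_i^\ub\bigr)_{1\le i\le N,\ \ub\in\cB}\ne0 .
$$
Put $\psi_i:=\log|g|_v-\log|g(t_i)|_v$. By~\eqref{ehl},~\eqref{eG} and~\eqref{etsmall},
$$
\int\psi_i=\h(P_0)\ge\frac H{2n},\qquad |\psi_i|\le3(1+H)G .
$$

Fix a place $v$. Apply Lemma~\ref{leminor} to the monomials with exponents in $\cB'$ and $\cB$, and let $J\subset\cB$ be the set of rows of the resulting minor. Up to sign, $\Omega_J\Theta$ is the determinant with the $N'$ columns $\bigl(g(t_i)t_i^\ub\bigr)_i$, $\ub\in\cB'$, and the $N-N'$ columns $\bigl(t_i^\ub\bigr)_i$, $\ub\in\cB\smallsetminus J$. Each of its $N!$ terms contains the factor $g(t_i)$ for all but $N-N'$ values of $i$. Consequently,
$$
\log|\Theta|_v\le\bigl(N\log N+O(N)\bigr)\iota+nE\sum_i|\ell(t_i)|-\sum_i\psi_i+3(N-N')(1+H)G .
$$
Integrate and divide by $N$. The product formula yields
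$$
\frac H{2n}\le\log N+O(1)+(1+H)\Bigl(nED^{-\kappa}+\frac{3nD}E\int G\Bigr).
$$
Recall that $\int G=O(D)$. Choosing first $a_2$ and then $\kappa$ large, we make the last bracket smaller than $1/(4n)$. Since $\log N=O(\log D)$, this proves~\eqref{eHsmall}.

\subsection{Using equidistribution}

Assume~\eqref{eHsmall}. We now put $N:=D^{a_3}$, where $a_3$ is a large integer constant, and show that $|\cA'|<N$. In this subsection the implied constants do not depend on $a_3$ either. Suppose that $t_1,\ldots,t_N$ are distinct points of the form $t(P)$, and put $y_i:=g(t_i)\in\Lambda$.

For an embedding $\sigma$, let $z_i$ be the point of the unit torus obtained by dividing each coordinate of $\sigma t_i$ by its modulus. For $\ub\in\Z^k$ put $\chi_\ub:=(z_i^\ub)_i\in\C^N$. We give $\C^N$ its usual inner product and norm $\|\cdot\|_2$.

Let $0<|\ub|\le4D$ and $i\ne j$. If $\kappa$ is large in terms of $a_3$, then $(t_i/t_j)^\ub$ satisfies the hypotheses of Lemma~\ref{leweyl}, by property~(3),~\eqref{etsmall} and~\eqref{eHsmall}. Hence $\bigl|\E\bigl(z_i^\ub\bar z_j^\ub\bigr)\bigr|\le1/N$. It follows that every fixed $u\in\C^N$ satisfies
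\begin{equation}
\label{ebessel}
\E|\langle u,\chi_\ub\rangle|^2\le2\|u\|_2^2 .
\end{equation}

Let $U\le\C^N$ be spanned by $\mathbf 1=(1,\ldots,1)$ and the vectors $(\log|\sigma y_i|)_i$, for all $\sigma$. Since the $y_i$ lie in a group of rank at most $s$, we have $\dim U\le s+1\le D$. Let $\pi$ be the orthogonal projection onto $U$. Applying~\eqref{ebessel} to an orthonormal basis of $U$, we get $\E\|\pi\chi_\ub\|_2^2\le2D$.

By Markov's inequality,~\eqref{eG},~\eqref{etsmall} and~\eqref{eHsmall}, there is an embedding $\sigma$ for which all the following inequalities hold:
\begin{gather}
\label{egoodone}
\|\pi\chi_\ub\|_2\le D^{O(1)}\quad(0<|\ub|\le4D),\qquad \max_i\bigl|\log|\sigma y_i|\bigr|\le D^{O(1)},\\
\label{egoodtwo}
\max_j\bigl|\log|\sigma\alpha_j|\bigr|=O(\log D),\qquad \sum_i|\ell(t_i)(\sigma)|\le ND^{O(1)-\kappa}.
\end{gather}
We identify $K$ with a subfield of $\C$ by this $\sigma$. Put $A:=\sum_j|\alpha_j|^2$ and define $p,q\in\R^N$ by
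$$
p_i:=|y_i|^2-A,\qquad q_i:=\log|y_i|^2-\log A .
$$
Then $q\in U$ and $\|q\|_2\le D^{O(1)}\sqrt N$. We shall estimate $\langle p,q\rangle$ in two ways.

On the unit torus we have $|g(z)|^2-A=\sum_{0<|\ub|\le2D}\gamma_\ub z^\ub$, with $|\gamma_\ub|\le D^{O(1)}$. For large $\kappa$, it follows from~\eqref{egoodtwo} that
\begin{equation}
\label{ep}
\Bigl\|p-\sum_\ub\gamma_\ub\chi_\ub\Bigr\|_2\le1 .
\end{equation}
Hence $\|\pi p\|_2\le D^{O(1)}$ by~\eqref{egoodone}, and
\begin{equation}
\label{eupper}
\langle p,q\rangle=\langle\pi p,q\rangle\le D^{O(1)}\sqrt N .
\end{equation}

For the lower bound, let $\ue_j$ and $\ue_{j'}$ be the lexicographically largest and smallest exponents of $g$, and put $\ub_0:=\ue_j-\ue_{j'}$. Then $\gamma_{\ub_0}=\alpha_j\bar\alpha_{j'}$, so $|\gamma_{\ub_0}|\ge D^{-O(1)}$. For $\ub\ne\ub_0$ we have
$$
|\langle\chi_\ub,\chi_{\ub_0}\rangle|=|\langle\pi\chi_{\ub-\ub_0},\mathbf 1\rangle|\le D^{O(1)}\sqrt N .
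$$
Pairing~\eqref{ep} with $\chi_{\ub_0}$, we obtain $\|p\|_2\ge D^{-O(1)}\sqrt N-D^{O(1)}$. By the mean value theorem,
$$
p_iq_i\ge\frac{p_i^2}{\max\{|y_i|^2,A\}}\ge D^{-O(1)}p_i^2 .
$$
So, for large $a_3$, we have $\langle p,q\rangle\ge D^{-O(1)}N$, and this contradicts~\eqref{eupper}. Proposition~\ref{prcluster} is proved.\qed

\section{Proof of Theorem~\ref{thmain}}
\label{sproof}

Let $\cA$ be a finite set of points $(x_1,\ldots,x_n)$ coming from non-degenerate solutions of~\eqref{emain}, and put $R:=r+s+2$. We must show that $|\cA|\le R^{O(r+1)}$.

\subsection{Two reductions}

Consider the $\Q$-algebra generated by the coordinates of these points, the inverses of all the subsums, and the inverses of the non-zero differences of coordinates. Its quotient by a maximal ideal is a number field $K$. Reduction keeps the solutions distinct and non-degenerate, and it does not increase the ranks of the groups that they generate. So we may assume that we are in the setting of Section~\ref{sclusters}.

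Next we reduce to a separated set, using induction on $n$. For $n=1$ every set of solutions is separated. Let $n\ge2$, and consider the solutions with a given value $\xi$ of $x_j/x_{j'}$, where $j'<j$. By non-degeneracy, $\xi\ne-1$. Replace $x_{j'}+x_j$ by the single term $(1+\xi)x_{j'}$, and divide the equation by $1+\xi$ if $j'=0$. This maps our solutions injectively to non-degenerate solutions of an equation~\eqref{emain} with $n-1$ in place of $n$, for groups of ranks at most $r+1$ and $s+1$. By induction, there are $R^{O(r+1)}$ of them. A greedy choice therefore gives a separated subset of $\cA$ with at least $|\cA|R^{-O(r+1)}$ elements. Thus we may assume that $\cA$ is separated.

\subsection{Counting}

Let $V$ be the real span of $\ell(\Gamma)$. It is a normed space of dimension at most $r$. Let $L=R^{O(1)}$ be sufficiently large, and cover the unit sphere of $V$ by at most $(3L)^r$ balls of radius $1/L$ with centres on the sphere.

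Fix one centre $w$. Consider the points $P\in\cA$ with $H(P)\ge L$ for which $\ell(P)/H(P)$ lies in the corresponding ball. Let $P_1$ be one with the smallest $H(P)$. Let $P_{i+1}$ be one with the smallest $H(P)$ subject to $H(P)\ge LH(P_i)$, as long as such a point exists. With $H_i:=H(P_i)$, this is an $L$-chain. By~\eqref{eG}, the product formula and~\eqref{ehl},
$$
\frac{\lambda_f(P_i)}{H_i}\le2G,\qquad \int\frac{\lambda_f(P_i)}{H_i}\ge\frac{\h(P_i)}{H_i}\ge\frac1{2n} .
$$
Proposition~\ref{prchain} applies with $f_i=f$, with $2G$ in place of $G$, and with $O(R)$ in place of $R$. So the chain has length $R^{O(1)}$.

It follows that all the numbers $H(P)$, for $P\in\cA$, lie in $R^{O(r+1)}$ intervals of the form $[H,L(1+H))$ with $H\ge0$. For one such interval, the vectors $\ell(P)$ lie in a ball of $V$ of radius $L(1+H)$. This ball is covered by $(5LR^c)^r$ sets of diameter at most $R^{-c}(1+H)$, where $c$ is as in Proposition~\ref{prcluster}. Each of these sets accounts for $R^{O(r+1)}$ points of $\cA$, by that proposition. Altogether $|\cA|\le R^{O(r+1)}$.\qed

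\subsection{The corollaries}

For Corollary~\ref{cosums}, let $\rho$ be the rank of the group generated by the sums. Dividing each sum by $x_1$, we get $N$ distinct non-degenerate solutions of~\eqref{emain} with $n=k-1$, for groups of ranks at most $r$ and $\rho+r$. Hence $N\le(\rho+2r+2)^{C(k-1)(r+1)}$, which gives the result.

For Corollary~\ref{corec}, the number of $k$ for which some subsum of $u_k$ vanishes is bounded in terms of $n$, by \cite[Theorem~1.2]{ESS02}. For the other $k$ with $u_k\in\Lambda$, division by $\gamma_0\alpha_0^k$ gives distinct non-degenerate solutions of~\eqref{emain}, for groups of ranks at most $2$ and $s+2$. Now apply Theorem~\ref{thmain}.\qed

\section{Proof of Theorem~\ref{thasym}}
\label{sasym}

In this section the constants in $O(\cdot)$ and $\ll$ depend only on $\Lambda$. The notation $o(\cdot)$ refers to $H\to\infty$, with all other parameters fixed.

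Write $\Lambda=\mu\times\Lambda_0$ with $\Lambda_0\cong\Z^r$. The height is a norm on $\Lambda_0\otimes\R$. So $|\Lambda(H)|$ is asymptotic to a positive multiple of $H^r$, and for every $Y>0$ there are $O(Y^r)$ non-torsion elements of height at most $Y$. For a prime $p$ dividing $|\mu|$, the $p$th powers have index $p^{r+1}$ in $\Lambda$. Hence
$$
|\cR(H)|\sim\frac12\prod_{p\,\mid\,|\mu|}\bigl(1-p^{-r-1}\bigr)\,|\Lambda(H)| .
$$

Let $\Sigma(H)$ be the group generated by the numbers $x-1$ with $x\in\Lambda(H)\smallsetminus\{1\}$. By~\eqref{eobvious} and induction on the height, it is generated modulo $\langle-1,\Lambda\rangle$ by the $x-1$ with $x\in\cR(H)$ or $x\in\mu\smallsetminus\{1\}$. So both assertions will follow if we show that its rank modulo $\Lambda$ is at least $|\cR(H)|-o(H^r)$.

\subsection{Primitive parts}

Choose one element $t$ from each pair of mutually inverse primitive elements of $\Lambda_0$. We may assume that each $x\in\cR(H)$ has the form $\zeta t^k$, with $\zeta\in\mu$ and $k\ge1$. Fix a large integer $k_0$. Let $\cX\subset\cR(H)$ consist of the elements with $k\le k_0$ and $\h(x)\ge H/k_0$. Since $r\ge2$, we have $|\cR(H)\smallsetminus\cX|\ll H^r/k_0$.

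Let $\Phi_{\zeta,k}(T)$ be the product of $T-\omega$ over those roots $\omega$ of $\zeta T^k-1$ whose order modulo $\mu$ is exactly $k$. These polynomials are pairwise coprime, and
$$
\zeta T^k-1=\zeta\prod_{k'\mid k,\ \ \xi\in\mu,\ \ \xi^{k/k'}=\zeta}\Phi_{\xi,k'}(T).
$$
By induction on $k$, the number $\phi(x):=\Phi_{\zeta,k}(t)$ belongs to $\mu\,\Sigma(H)$.

If $x=\zeta t^k$ is reduced, then $\Phi_{\zeta,k}$ is not constant. Indeed, a root $\omega$ of $\zeta T^k-1$ is omitted only if $\omega^{k/p}\in\mu$ for some prime $p\mid k$. In that case $x$ is a $p$th power in $\Lambda$, so $p$ does not divide $|\mu|$, and $\omega^{k/p}$ is the unique $p$th root of $\zeta^{-1}$ in $\mu$. Thus each $p$ removes at most one coset of index $p$ from the set of $k$ roots. By the Chinese remainder theorem, some root remains.

Let $K$ contain $\Lambda$ and the roots of unity of order dividing $k_0!\,|\mu|$. Let $S$ be a finite set of places, containing the infinite ones, such that $k_0!\,|\mu|$ and all the elements of $\Lambda$ are $S$-units. For $x\in\cX$ put
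$$
m_x(v):=-\log|\phi(x)|_v\quad(v\notin S),\qquad m_x(v):=0\quad(v\in S).
$$
Outside $S$ we have $0\le m_x\le-\log|x-1|_v$. For large $H$, with $\beta:=1/(2k_0^2)$, we claim that
\begin{equation}
\label{emass}
\beta H\le\int m_x\le2H,\qquad \max_{x\ne y}\int\min\{m_x,m_y\}=o(H).
\end{equation}

The upper bound for $\int m_x$ is clear. For the lower bound, take a root $\omega$ of $\Phi_{\zeta,k}$. Then $\h(t-\omega)\ge H/k_0^2-\log2$, and by Baker's inequality (see \cite[Subsection~3.2]{BL26}) the places in $S$ contribute $o(H)$ to $\int\log^+|t-\omega|_v^{-1}$.

If $x\ne y$ have the same $t$, then $\min\{m_x,m_y\}=0$, because the differences of the roots of unity involved are $S$-units. Otherwise $x$ and $y$ are multiplicatively independent. In that case the theorem of Corvaja and Zannier \cite[Corollary~1]{CZ05} states that, for every $\eps>0$,
$$
\int\min\bigl\{\log^+|x-1|_v^{-1},\log^+|y-1|_v^{-1}\bigr\}\le\eps\max\{\h(x),\h(y)\}+O_\eps(1).
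$$
This proves~\eqref{emass}.

\subsection{Places shared by many elements}

Fix an integer $J\ge2$, and let $\tau(v)$ be the $J$th largest of the numbers $m_x(v)$, for $x\in\cX$. The following estimate adapts Matthews' argument on reductions of finitely generated groups~\cite{Ma82}.

\begin{lemma}
\label{leshared}
We have $\sum_{x\in\cX}\int\min\{m_x,\tau\}\ll H^{r+1}J^{-1/r}$.
\end{lemma}

\begin{proof}
For $u>0$, let $\nu(v,u)$ be the number of $x\in\cX$ with $m_x(v)\ge u$. The sum in question equals $\int\bigl(\int_0^{\tau(v)}\nu(v,u)\,du\bigr)$, and $\nu(v,u)\ge J$ throughout the range of integration.

The elements counted by $\nu(v,u)$ belong to the torsion-free group
$$
\Lambda_{v,u}:=\{z\in\Lambda:|z-1|_v\le e^{-u}\}.
$$
Suppose that $2^jJ\le\nu(v,u)<2^{j+1}J$. By the box principle, the quotient of two of these elements is a non-torsion $z\in\Lambda_{v,u}$ of height at most $Y_j$, where $Y_j\ll H(2^jJ)^{-1/r}$. There are $O(Y_j^r)$ possible $z$. For each of them, the set of pairs $(v,u)$ with $v\notin S$ and $z\in\Lambda_{v,u}$ has measure at most $\h(z-1)\ll\h(z)\le Y_j$. So our sum is $\ll\sum_{j\ge0}2^jJ\,Y_j^{r+1}\ll H^{r+1}J^{-1/r}$.
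\end{proof}

\subsection{Completing the proof}

Put $M:=\max_{x\in\cX}m_x$, so that $\int M\ll H^{r+1}$. For $x,y\in\cX$ define
$$
E_x:=\bigl\{v:m_x(v)>\max\{\tau(v),J^{-2}M(v)\}\bigr\},\qquad g_{xy}:=\int_{E_x}m_y .
$$
At each place, fewer than $J$ elements $x$ satisfy $m_x>\tau$. Together with Lemma~\ref{leshared}, this gives
$$
\sum_{x\in\cX}\Bigl(\int m_x-g_{xx}\Bigr)\le\sum_{x\in\cX}\int\min\{m_x,\tau\}+J^{-1}\int M\ll H^{r+1}J^{-1/r}.
$$
Take $J$ large in terms of $k_0$. By~\eqref{emass}, we then have $g_{xx}\ge\beta H/2$ for all $x$ in a subset $\cX'\subset\cX$ with $|\cX\smallsetminus\cX'|\le H^r/k_0$.

On $E_x$ we have $m_y\le J^2\min\{m_x,m_y\}$. So~\eqref{emass} gives $g_{xy}=o(H)$ uniformly for $x\ne y$. Since each place lies in fewer than $J$ of the sets $E_x$, we also have $\sum_{x,y}g_{xy}\ll JH^{r+1}$. Write the matrix $(g_{xy}/g_{xx})_{x,y\in\cX'}$ as $I+B$, where $I$ is the identity matrix. The last two estimates show that the sum of the squares of the entries of $B$ is $o(H^r)$.

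We finish with the usual argument for perturbed identity matrices (compare~\cite{Al09}). The matrix $B$ acts as $-1$ on the kernel of $I+B$, so the dimension of this kernel is at most the sum of the squares of the entries of $B$. Every multiplicative relation modulo $\Lambda$ between the numbers $\phi(y)$, for $y\in\cX'$, gives a vector in the kernel. Therefore $\Sigma(H)$ has rank at least
$$
|\cR(H)|-O(H^r/k_0)-o(H^r)
$$
modulo $\Lambda$. Since $k_0$ is arbitrary, Theorem~\ref{thasym} follows.\qed

\medskip
Unlike Theorem~\ref{thmain}, this theorem is not effective, because the theorem of Corvaja and Zannier is not.

\end{document}
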